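\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\Qb{\overline{\mathbb Q}}
\newcommand\V{\mathcal V}
\newcommand\HH{\bar{\mathcal H}}
\newcommand\OO{\mathcal O}
\newcommand\hh{\mathfrak h}
\newcommand\dR{\mathrm{dR}}
\newcommand\HT{\mathrm{HT}}
\DeclareMathOperator\End{End}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\Gr{Gr}
\DeclareMathOperator\Gal{Gal}
\DeclareMathOperator\ord{ord}

\begin{document}

\title[Isogeny classes]{On the Zariski closure of an isogeny class in a family of motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, in a family of motives over $\Qb$, the Zariski closure of the set of fibers isomorphic to a given motive over $\Qb$ is a finite union of weakly special subvarieties of Shimura type. This is the Andr\'e--Pink--Zannier conjecture for motivic isogeny classes, with no restriction on the weight or the Hodge numbers.
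\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a smooth irreducible quasi-projective variety over $\Qb\subset\C$ and $f:X\to S$ be a smooth projective morphism with connected fibers. A \emph{family of motives} $M$ over $S$ is a direct summand $\V$ of some $R^nf_*\Q(j)$, cut out by a flat projector whose values are motivated in the sense of Y.~Andr\'e~\cite{An}. The whole cohomology and its primitive part are examples. Each $s\in S(\C)$ gives an Andr\'e motive $M_s$ with Betti realization $V_s$. The \emph{isogeny class} of a motive $M_0$ over $\Qb$ is the set
\begin{equation}
\Sigma=\{s\in S(\C): M_s\cong M_{0,\C}\}.
\end{equation}
Thus $s\in\Sigma$ whenever an algebraic correspondence identifies $V_s$ with the Betti realization of $M_0$. For the $H^1$ of an abelian scheme, $\Sigma$ is an isogeny class in the usual sense.

For an irreducible closed subvariety $Z\subset S_\C$, let $\hh_Z$ be the Lie algebra of the algebraic monodromy group of $\V$ on the smooth locus of $Z$. It is semisimple and is a Hodge substructure of $\End V_s$. Let $r(Z)$ be the generic rank of the period map on $Z$, and put $d(Z)=\dim\hh_{Z,\C}/F^0$. The periods of $Z$ lie in an orbit $D_Z$ of the real monodromy group, of dimension $d(Z)$, so $r(Z)\le d(Z)$. We say that $Z$ is \emph{of Shimura type} if $r(Z)=d(Z)$. In that case $D_Z$ is Hermitian, by Griffiths transversality, and $Z$ dominates a connected Shimura variety, possibly a point. We say that $Z$ is \emph{weakly special} if it is maximal among the irreducible closed subvarieties with the same monodromy algebra. Our main result is as follows.

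\begin{theorem}\label{t.main}
Every irreducible component of the Zariski closure of $\Sigma$ is weakly special and of Shimura type.
\end{theorem}

When the monodromy is simple, the exceptional set does not depend on $M_0$.

\begin{corollary}\label{c.simple}
Suppose that the period map is an immersion, that $\hh_S$ is simple over $\Q$, and that $S$ is not of Shimura type. Then there is a dense open subset $S^\circ\subset S$ such that each motive is isomorphic to $M_s$ for at most finitely many $s\in S^\circ(\Qb)$.
\end{corollary}

\begin{corollary}\label{c.examples}
\textup{(a)} A motive over $\Qb$ is isomorphic to $h^3$ of at most finitely many smooth members of the Dwork family $x_0^5+\dots+x_4^5=5tx_0\cdots x_4$.

\textup{(b)} Fix $n\ge2$ and a degree at least $n+3$. There is a dense open subset of the moduli space of smooth hypersurfaces of that degree in $\mathbb P^{n+1}_{\Qb}$ in which each motive occurs at most finitely often as $h^n_{\mathrm{prim}}$.
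\end{corollary}

For subvarieties of Shimura varieties, the assertion of Theorem~\ref{t.main} is the conjecture of Andr\'e, Pink and Zannier (see~\cite{Pink}). M.~Orr~\cite{Orr1} proved it for curves in $\mathcal A_g$. R.~Richard and A.~Yafaev~\cite{RY} proved it for Shimura varieties of abelian type, using a uniform integral form of Faltings's isogeny theorem. Richard~\cite{Ri} has since treated the universal abelian variety, and the Zilber--Pink conjecture for mixed Shimura varieties has been announced in~\cite{OAI}. These works concern Shimura varieties and do not apply to the families of Corollary~\ref{c.examples}.

For a general variation with $r(S)<d(S)$, the points of $\Sigma$ lie in the atypical Hodge locus of the sum of $\V$ and the constant variation given by $M_0$. Their non-density is therefore a case of the Zilber--Pink conjecture of B.~Klingler~\cite{Kl}, in the form~\cite[Conjecture 2.5]{BKU}. G.~Baldi, Klingler and E.~Ullmo proved the part of that conjecture which concerns positive period dimension. Theorem~\ref{t.main} belongs to the zero-dimensional part, which they leave open. It is unconditional: we assume neither the Tate conjecture nor the semisimplicity of Galois representations. We do use that the isomorphisms are motivated. The same statement for arbitrary isomorphisms of rational Hodge structures follows under the Hodge conjecture, but is not proved here.

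An induction on the rank of the period map reduces Theorem~\ref{t.main} to the following case.

\begin{theorem}\label{t.key}
Suppose that $\dim S>0$ and that there is a dense Zariski open set $U\subset S_\C$ on which the period map is an immersion and which meets no positive-dimensional subvariety of Shimura type. Then $\Sigma$ is not Zariski dense.
\end{theorem}

\subsection*{Overview}
An isomorphism $M_0\to M_s$ pulls the integral cohomology of $X_s$ back to a lattice in the Betti realization of $M_0$. In section~\ref{s.families} we review families of motives and state two results about these lattices. Theorem~\ref{t.orbits} says that a lattice either has many Galois conjugates close to itself or is stable under a fixed open subgroup of the Galois group. Theorem~\ref{t.height} says that in the second case $s$ has bounded height. Their proofs are postponed.

Section~\ref{s.reductions} derives Theorem~\ref{t.main} and its corollaries from Theorem~\ref{t.key}. Section~\ref{s.count} proves Theorem~\ref{t.key} by the counting method of Pila and Zannier~\cite{PZ}. In~\cite{Orr1,RY} one counts isogenies from the base point, and a form of Faltings's theorem is needed to control their degrees. We count isogenies between Galois conjugates of $s$ instead, and never bound the isogeny from $M_0$. Comparing conjugates by Hecke operators of controlled degree is an idea of Edixhoven and Yafaev~\cite{EY}.

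Section~\ref{s.orbits} proves Theorem~\ref{t.orbits}. Sections~\ref{s.norms} and~\ref{s.height} prove Theorem~\ref{t.height}. They follow the method of Faltings and Raynaud~\cite{Fa,Ra}, as extended to motives by Kato~\cite{Kato} and Koshikawa~\cite{Ko}. Koshikawa bounds the heights in an isogeny class over a fixed number field and studies them over curves and over projective bases; see also~\cite{Lin}. We need arbitrary bases and points over varying fields, so we give the argument in full.

\subsection*{Notation}
\begin{itemize}
\item[---] $G_k$ is the absolute Galois group of a field $k$, and $I_v$ is an inertia group;
\item[---] $V_{s,\Z}$ is the image of the integral cohomology of $X_s$ in $V_s$, and $m$ is its rank;
\item[---] for lattices $\Lambda,\Lambda'$ in a vector space over $\Q$ or $\Q_\ell$, $\delta(\Lambda,\Lambda')$ is the least positive integer $N$ with $N\Lambda\subset\Lambda'$ and $N\Lambda'\subset\Lambda$;
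\item[---] on $\C_p$ we normalize $\ord p=1$ and $|p|=1/p$;
\item[---] $n_v$ is the local degree over $\Q$ of a place $v$ of a number field.
\end{itemize}

\section{Families of motives}\label{s.families}

\subsection*{Motives}
We use the following facts from~\cite{An}.
\begin{itemize}
\item[(a)] Motives form a semisimple Tannakian category, and base change from $\Qb$ to $\C$ is fully faithful.
\item[(b)] Morphisms can be conjugated by field automorphisms, and a morphism over $\Qb$ is defined over a number field. A morphism induces a map of Hodge structures for every complex embedding.
\item[(c)] A flat section of $R^{2i}f_*\Q(i)$ over a connected complex variety which is motivated at one point is motivated at every point \cite[Th\'eor\`eme 0.5]{An}.
\end{itemize}
The $p$-adic de Rham comparison isomorphism respects algebraic correspondences (see~\cite[\S3]{BS}), and hence motivated ones.

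A relatively ample class gives a flat motivated polarization $Q$ of $\V$. Using $X\times_SX$, we see that $\End M$ is a family of motives of weight zero. It has the same invariants $\hh_Z$, $r(Z)$ and $d(Z)$ as $M$, and the isogeny class of $\End M_0$ contains $\Sigma$.

\subsection*{Monodromy}
The next lemma is essentially in~\cite[\S5]{An}.

\begin{lemma}\label{l.mono}
Let $Z\subset S_\C$ be an irreducible subvariety.
\begin{itemize}
\item[(a)] If $\V$ has finite monodromy on $Z$, the motives $M_s$ for $s\in Z$ are all isomorphic.
\item[(b)] For a smooth point $s$ of $Z$, the subspace $\hh_Z\subset\End V_s$ is a submotive.
\end{itemize}
\end{lemma}

\begin{proof}
(a) On a connected finite \'etale cover of $Z$, the identity of one fiber extends to a flat trivialization of $\V$. By fact (c) it is motivated everywhere.

(b) Pass to a finite \'etale cover of the smooth locus of $Z$ on which the algebraic monodromy group $H$ is connected. By~\cite[4.1.1]{De}, the $H$-invariants in a tensor construction on $V_s$ are the image of the cohomology of a smooth compactification of a fiber power of $X$ over this cover. So they form a submotive. Since $H$ is reductive, it is the group fixing all these invariants. Hence the motivic Galois group of $M_s$ normalizes $H$ and preserves $\hh_Z$.
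\end{proof}

\subsection*{Semistable families}
We call $M$ \emph{semistable} if it has weight zero, $S$ is the complement of a normal crossing divisor in a smooth projective variety $\bar S$, and $f$ extends to a weakly semistable projective morphism $\bar f:\bar X\to\bar S$. The last condition means that $\bar f$ is log smooth and saturated for the log structures given by $S$ and $X$. The local monodromy is then unipotent.

\begin{lemma}\label{l.semistable}
For any family $M$ there is a semistable family which agrees, on a dense open set, with the pullback of $\End M$ to a finite \'etale cover of a dense open subset of $S$.
\end{lemma}

\begin{proof}
By~\cite[Theorem 0.3]{AK}, a projective model of $X\times_SX\to S$ becomes weakly semistable after an alteration of the base and a modification $\pi$ of the total space. On general fibers, $\pi^*$ and $\pi_*$ exhibit the old cohomology as a summand of the new. The resulting projector extends flatly over the complement of the boundary.
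\end{proof}

\subsection*{Lattices}
Let $M$ have weight zero, let $s_0\in S(\Qb)$, and put $M_0=M_{s_0}$, $V_0=V_{s_0}$ and $\Lambda_0=V_{s_0,\Z}$. Choose a number field $k$ over which $f$, $s_0$, the projector and $Q$ are defined, as well as all motivated endomorphisms of $M_0$ and all motivated bilinear forms on it.

We have representations $\rho_\ell$ of $G_k$ on $V_0\otimes\Q_\ell$, with images $\Gamma_\ell$. A lattice $\Lambda\subset V_0$ is determined by its completions $\Lambda_\ell$, so $G_k$ acts on the set of lattices, with finite orbits.

For $s\in S(\Qb)$ and an isomorphism $g:M_0\to M_s$, put $\Lambda_g=g^{-1}(V_{s,\Z})$. An element $\sigma\in G_k$ gives an isomorphism $\sigma g:M_0\to M_{\sigma s}$, whose \'etale realization is $\sigma\circ g\circ\sigma^{-1}$. Therefore
\begin{equation}\label{e.conj}
\Lambda_{\sigma g}=\sigma\Lambda_g .
\end{equation}

Here are our two results on lattices.

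\begin{theorem}\label{t.orbits}
There is a constant $\kappa>0$, and for each $B>0$ a finite extension $k_B/k$, with the following property. If a lattice $\Lambda\subset V_0$ is not fixed by $G_{k_B}$, then for some $N\ge B$ its $G_k$-orbit contains $N$ distinct lattices $\Lambda'$ with $\delta(\Lambda,\Lambda')\le N^\kappa$.
\end{theorem}

\begin{theorem}\label{t.height}
Suppose that $M$ is semistable and $r(S)=\dim S$. Let $h$ be an ample height on $\bar S$. There is a dense open set $S_1\subset S$ such that, for each finite extension $k'/k$, $h$ is bounded on the set of $s\in S_1(\Qb)$ admitting an isomorphism $g:M_0\to M_s$ with $\Lambda_g$ fixed by $G_{k'}$.
\end{theorem}

\subsection*{Galois representations}
In proving these two theorems we may enlarge $k$. We can then arrange the following, for some positive integer $c$.
\begin{itemize}
\item[(G1)] For $v\nmid\ell$, the group $\rho_\ell(I_v)$ is unipotent~\cite[6.3.2]{Ber}.
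\item[(G2)] Let $v\nmid\ell$ lie outside a fixed finite set of places. The eigenvalues $\alpha$ of Frobenius at $v$ lie in a finite set which depends only on $v$. They are algebraic of degree at most $c$, all their conjugates have absolute value $1$, and $(Nv)^c\alpha^{\pm1}$ is integral. No ratio of two of them is a root of unity other than $1$.
\item[(G3)] For large $\ell$, the prime $\ell$ is unramified in $k$, and $\rho_\ell$ is crystalline above $\ell$ with weights in $[-c,c]$.
\item[(G4)] For $\ell\le m+1$, the group $\Gamma_\ell$ acts trivially on $\Lambda_0/\ell^2\Lambda_0$.
\item[(G5)] The map $G_k\to\prod_\ell\Gamma_\ell$ is surjective.
\end{itemize}
Condition (G2) follows from the Weil conjectures for $X_{s_0}$. Its last sentence holds once $G_k$ acts trivially on $H^n(X_{s_0},\Z_3(j))/3$. Conditions (G1)--(G4) persist under finite extension, and (G5) holds after one more extension by Serre's independence theorem~\cite{Se}.

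\section{Reductions}\label{s.reductions}

In this section we assume Theorem~\ref{t.key}. The statements to be proved are unaffected by finite \'etale covers of $S$, so we suppose that the monodromy is trivial modulo $3$. Its Zariski closure is then connected. By~\cite[Theorem 1.1]{BBT}, the period map factors through a dominant algebraic morphism $\varphi:S_\C\to P$ with $\dim P=r(S)$, and $\V$ is pulled back from $P$. By Lemma~\ref{l.mono}(a), $\Sigma$ is a union of connected components of fibers of $\varphi$.

\begin{lemma}\label{l.slice}
If $\Sigma$ is Zariski dense in $S$, there is a smooth irreducible locally closed subvariety $S'\subset S$ over $\Qb$ such that $\dim S'=r(S')=r(S)$, $\hh_{S'}=\hh_S$, and $\Sigma\cap S'$ is dense in $S'$.
\end{lemma}

\begin{proof}
Replace $P$ by its normalization in $\C(S)$ and shrink the source and target, so that $P$ is smooth and $\varphi$ has irreducible fibers. Choose a $\Qb$-point where $d\varphi$ has rank $r(S)$, and choose $S'$ of dimension $r(S)$ through this point and transverse to the fiber. Then $S'$ dominates $P$. Now $\Sigma$ is a union of fibers and has dense image in $P$, so $\Sigma\cap S'$ is dense in $S'$. A dominant map of smooth varieties has image of finite index on fundamental groups. Hence $\hh_{S'}$ and $\hh_S$ both equal the monodromy algebra on $P$.
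\end{proof}

A weakly special subvariety $Z$ is \emph{atypical} if $r(S)-r(Z)<d(S)-d(Z)$. We use the geometric Zilber--Pink theorem of~\cite{BKU} in the form given by Baldi and Urbanik.

\begin{theorem}[{\cite[Theorem 7.1]{BU}}]\label{t.BU}
There are finitely many Hodge subdata $(G_i,D_i)$ of the generic Hodge datum $(G,D)$ of $\V$, and normal subgroups $N_i\subset G_i$, such that for each maximal atypical $Z$ the domain $D_Z$ is, up to an integral translate, an orbit $N_i(\R)^+y$ with $y\in D_i$.
\end{theorem}

\begin{lemma}\label{l.ideal}
Suppose that $\dim S=r(S)<d(S)$ and that there is no open set $U$ as in Theorem~\ref{t.key}. Then there is a nonzero ideal $\hh_1\subset\hh_S$ and a Zariski dense collection of subvarieties $Z$ with
\begin{equation}\label{e.atyp}
\hh_Z=\hh_1,\qquad \dim Z>0,\qquad \dim S-\dim Z<d(S)-d(Z).
\end{equation}
\end{lemma}

\begin{proof}
By hypothesis, the positive-dimensional subvarieties of Shimura type which meet the immersion locus are Zariski dense. Their weakly special closures are of Shimura type, and so are atypical because $r(S)<d(S)$. We thus obtain a dense collection of maximal atypical $Z$ with $\dim Z=r(Z)>0$. We may assume that they have the same index $i$ in Theorem~\ref{t.BU}. The Hodge locus defined by $D_i$ is algebraic~\cite{CDK} and dense, so $G_i=G$. Thus $\mathfrak n=\operatorname{Lie}N_i$ is an ideal of $\mathfrak g=\operatorname{Lie}G$.

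At a point of $D_Z$, the Hodge substructures $\hh_Z$ and $\mathfrak n$ of $\mathfrak g$ have the same image in $\mathfrak g_\C/F^0$. So they have the same components of type $(a,-a)$ for $a\ne0$. These components generate an ideal of $\mathfrak g_\C$, which is also the sum of the simple factors of $\hh_{Z,\C}$ with nontrivial Hodge grading.

Every $\Q$-simple factor of $\hh_Z$ has nontrivial Hodge grading, since otherwise it would be compact and the integral monodromy would have finite image in it. Hence $\hh_Z$ is the smallest rational subspace whose complexification contains this ideal. So $\hh_Z$ is an ideal of $\mathfrak g$, and therefore of $\hh_S$. Finally, $\hh_S$ has only finitely many ideals.
\end{proof}

\begin{proposition}\label{p.dense}
If $\Sigma$ is Zariski dense in $S$, then $r(S)=d(S)$.
\end{proposition}

\begin{proof}
We induct on $r(S)$, over all families. If $r(S)=0$, the monodromy is finite and $d(S)=0$. Suppose that $0<r(S)<d(S)$. By Lemma~\ref{l.slice} we may assume that $\dim S=r(S)$. By Theorem~\ref{t.key}, Lemma~\ref{l.ideal} then applies.

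Let $\hh_2$ be the centralizer of $\hh_1$ in $\hh_S$, so that $\hh_S=\hh_1\oplus\hh_2$. Apply Lemma~\ref{l.mono}(b) to $S$ and to one of the subvarieties $Z$. It shows that $\hh_2$ is a submotive of $\End M_s$ at a point $s\in Z$. The orthogonal projector onto $\hh_2$ is flat and motivated at $s$, so it defines a family of motives $M'\subset\End M$ over $S$. Write $r'$ and $d'$ for its invariants on $S$. Its monodromy algebra is $\hh_2$, so $d'=d(S)-d(Z)$.

The family $M'$ has finite monodromy, and hence constant periods, on each $Z$. Some $Z$ meets the open set where the period map of $M'$ has rank $r'$. Therefore $r'\le\dim S-\dim Z$, and~\eqref{e.atyp} gives $r'<d'$ and $r'<r(S)$.

For $s\in\Sigma$, the motive $M'_s$ is isomorphic to a submotive of $\End M_0$. By semisimplicity these fall into finitely many isomorphism classes. So $M'$ has a dense isogeny class, which contradicts the induction hypothesis.
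\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
The set $\Sigma$ is stable under $\operatorname{Aut}(\C/\Qb)$, so each component $Y$ of its closure is defined over $\Qb$. Proposition~\ref{p.dense}, applied to the smooth locus of $Y$, shows that $Y$ is of Shimura type.

Let $Y'\supset Y$ be irreducible and closed, with the same monodromy algebra. Then $r(Y)\le r(Y')\le d(Y')=d(Y)=r(Y)$, so $\varphi(\Sigma\cap Y)$ is dense in $\varphi(Y')$. Every component of a fiber of $\varphi|_{Y'}$ has dimension at least $\dim Y'-r(Y)$, and those which meet $\Sigma$ lie in $\Sigma$. Hence the closure of $\Sigma\cap Y'$ has dimension $\dim Y'$. It follows that $Y'=Y$, so $Y$ is weakly special.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{c.simple} and~\ref{c.examples}]
If $\hh_S$ is simple, then~\eqref{e.atyp} is impossible, because it would force $d(Z)=d(S)$. So there is an open set $U$ as in Theorem~\ref{t.key}. By Theorem~\ref{t.main}, each isogeny class meets $U$ in a finite set. Take $S^\circ$ to be the complement of the closure of $S(\Qb)\setminus U$.

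The Dwork family has a summand with Hodge numbers $(1,1,1,1)$ and monodromy algebra $\mathfrak{sp}_4$~\cite{BH}. So $d(S)\ge4>r(S)$, and Theorem~\ref{t.main} gives (a).

For (b), let $S$ be \'etale over the moduli stack. The period map is an immersion by Griffiths's infinitesimal Torelli theorem. The algebra $\hh_S$ is the full orthogonal or symplectic algebra~\cite{Be}, and is simple. Since $h^{n,0}\ge2$, it has a nonzero component of type $(-n,n)$. Hence $r(S)\le\dim\hh_S^{-1,1}<d(S)$, and Corollary~\ref{c.simple} applies.
\end{proof}

\section{Non-density of the isogeny class}\label{s.count}

In this section we deduce Theorem~\ref{t.key} from Theorems~\ref{t.orbits} and~\ref{t.height}. Its hypothesis is preserved by the operations in Lemma~\ref{l.semistable}, so we assume that $M$ is semistable. Definable will mean definable in $\R_{\mathrm{an},\exp}$.

Cover $S(\C)$ by finitely many products of disks and sectors in charts of $\bar S$, and choose a flat integral basis of $\V$ on each. We obtain maps from these sets to a flag variety of $\C^m$. By~\cite[Theorems 1.3 and 1.5, \S4.5]{BKT}, which rests on the asymptotics of~\cite{CKS}, these maps are definable and the Hodge forms lie in finitely many Siegel sets. That is, there is a Siegel set $\mathfrak S=\mathfrak S\cdot\mathrm O(m)\subset\GL_m(\R)$ and finitely many $c_i\in\GL_m(\Q)$ such that each Hodge form is $x\mapsto|\gamma^{-1}x|^2$ with $\gamma$ in some $c_i\mathfrak S$.

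Let $\Omega$ be the definable set of flags attained over $U$. For each $s\in U$ fix a chart containing $s$, and let $x_s\in\Omega$ be the resulting flag. Over $U$ the fibers of our maps are definable and discrete. Hence the fibers of $s\mapsto x_s$ have bounded cardinality.

\begin{lemma}\label{l.arc}
Every connected semialgebraic subset of $\Omega$ is a point.
\end{lemma}

\begin{proof}
Otherwise $\Omega$ contains a semialgebraic arc. By Baire's theorem, a subarc lies in the image of a ball in $U$ on which the period map is an embedding. The Zariski closure of the arc is a complex curve. So there is an irreducible analytic curve germ $\eta\subset U$ whose periods lie in an irreducible algebraic curve $C$.

Let $Z$ be the Zariski closure of $\eta$. Then $C$ lies in the compact dual $\check D_Z$. In $Z\times\check D_Z$, the graph of the period map has codimension $d(Z)$, and $Z\times C$ has codimension $d(Z)-1$. Their intersection has a component of positive dimension whose projection is Zariski dense in $Z$.

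The Ax--Schanuel theorem~\cite[Theorem 1.1]{BT}, applied on the smooth locus of $Z$, says that a component with dense projection has codimension at least the sum of the two codimensions. Thus $\dim Z+d(Z)-1\ge2d(Z)-1$. Since $Z$ meets $U$, we have $r(Z)=\dim Z\ge d(Z)$. So $Z$ is of Shimura type, contrary to the choice of $U$.
\end{proof}

\begin{lemma}\label{l.count}
For each $\epsilon>0$ there is a constant $C_\epsilon$ with the following property. For $s\in U$ and $T\ge1$, at most $C_\epsilon T^\epsilon$ points $t\in U$ admit an isomorphism $a:V_s\to V_t$ of polarized rational Hodge structures with $\delta(aV_{s,\Z},V_{t,\Z})\le T$.
\end{lemma}

\begin{proof}
In the chosen bases, $a$ is a rational matrix with a common denominator at most $T$. Its determinant is $\pm1$, because the discriminant of $Q$ is constant. As $a$ is an isometry of Hodge forms, it lies in some $c_i\mathfrak S\mathfrak S^{-1}c_{i'}^{-1}$. By~\cite[Theorem 1.1]{Orr2}, the height of a rational matrix in $\mathfrak S\mathfrak S^{-1}$ is bounded polynomially in its determinant and denominators. So the height of $a$ is bounded by a fixed polynomial in $T$.

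We have $ax_s=x_t$. Thus $a$ lies in the fiber at $x=x_s$ of the definable family
$$
A_x=\{a\in\GL_m(\R): ax\in\Omega\}.
$$
We use the Pila--Wilkie theorem in the form~\cite[Theorem 3.6]{Pila}. For each $\epsilon'>0$, the rational points of $A_x$ of height at most $H$ lie in $O(H^{\epsilon'})$ blocks contained in $A_x$, uniformly in $x$. A block is connected, and near each of its points it coincides with a semialgebraic manifold. By Lemma~\ref{l.arc}, the map $a\mapsto ax$ is constant on each block. This bounds the number of flags $x_t$, and hence the number of points $t$.
\end{proof}

Let $S^\circ$ be the complement of the closure of $S(\Qb)\setminus U$. It is dense, open and defined over $\Qb$. The period map is an immersion on $S^\circ$, since the Kodaira--Spencer map is defined over $\Qb$. So $\Sigma\cap S^\circ$ is countable. It is also stable under $\operatorname{Aut}(\C/\Qb)$, and therefore consists of algebraic points. We may assume that it contains a point $s_0$ and that $M_0=M_{s_0}$. Choose $k$ as in section~\ref{s.families}, with $S^\circ$ defined over $k$.

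\begin{lemma}\label{l.conj}
Let $s\in S(\Qb)$ and let $g:M_0\to M_s$ be an isomorphism.
\begin{itemize}
\item[(a)] For $\sigma\in G_k$, the map $a=(\sigma g)g^{-1}:V_s\to V_{\sigma s}$ is an isomorphism of polarized Hodge structures, and $\delta(aV_{s,\Z},V_{\sigma s,\Z})=\delta(\Lambda_g,\sigma\Lambda_g)$.
\item[(b)] There is a constant $C_0$, depending only on $m$, such that the elements $\sigma$ with a given value of $\sigma s$ yield at most $C_0$ lattices $\sigma\Lambda_g$.
\end{itemize}
\end{lemma}

\begin{proof}
The form $g^*Q$ on $M_0$ is motivated, and hence defined over $k$. So $(\sigma g)^*Q=g^*Q$. Together with~\eqref{e.conj}, this gives (a).

If $\sigma s=\sigma's$, then $u=(\sigma g)^{-1}(\sigma'g)$ is a motivated automorphism of $M_0$ which preserves $g^*Q$ and sends $\sigma'\Lambda_g$ to $\sigma\Lambda_g$. It is defined over $k$, so it commutes with $G_k$ and permutes the orbit of $\Lambda_g$. Thus $u$ preserves the sum of the lattices in this orbit. It also preserves the Hodge form of $g^*Q$. So all such $u$ lie in one finite subgroup of $\GL_m(\Q)$, whose order is bounded in terms of $m$ by Minkowski's theorem.
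\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.key}]
Take $\kappa$ from Theorem~\ref{t.orbits}, put $\epsilon=1/(2\kappa)$, and fix $B>(C_0C_\epsilon)^2$. Let $s\in\Sigma\cap S^\circ$, and choose an isomorphism $g:M_0\to M_s$. All conjugates of $s$ over $k$ lie in $U$.

Suppose that $\Lambda_g$ is not fixed by $G_{k_B}$. Theorem~\ref{t.orbits} and Lemma~\ref{l.conj} then give $N\ge B$ and at least $N/C_0$ points of the kind counted in Lemma~\ref{l.count}, with $T=N^\kappa$. So $N/C_0\le C_\epsilon N^{1/2}$, which contradicts the choice of $B$.

Thus $\Lambda_g$ is fixed by $G_{k_B}$. The same two lemmas with $T=1$ show that $s$ has at most $C_\epsilon$ conjugates over $k_B$. By Theorem~\ref{t.height}, the points of $\Sigma\cap S^\circ\cap S_1$ also have bounded height. By Northcott's theorem this set is finite, so $\Sigma$ is not dense.
\end{proof}

\section{Galois orbits of lattices}\label{s.orbits}

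In this section we prove Theorem~\ref{t.orbits}, assuming (G1)--(G5). Call $u\in\Gamma_\ell$ a \emph{pro-$\ell$ element} if $u^{\ell^a}\to1$. These elements generate an open normal subgroup $\Gamma_\ell^+$, of index prime to $\ell$. We treat $\Gamma_\ell^+$ and the quotient separately.

\begin{lemma}\label{l.prol}
Let $u\in\Gamma_\ell$ be a pro-$\ell$ element and $N\ge\ell$ be a power of $\ell$. If $u^N$ fixes a lattice $L\subset V_0\otimes\Q_\ell$, then $\delta(L,u^iL)\le N^{2m}$ for all $i\in\Z$.
\end{lemma}

\begin{proof}
The hypothesis passes to powers of $u$, so it suffices to show that $N^{2m}uL\subset L$. There is an $e>1/(\ell-1)$ such that $\ord(\alpha-1)\ge e$ for every eigenvalue $\alpha$ of $u$. For $\ell>m+1$ we take $e=1/m$, as $u$ is unipotent modulo $\ell$. Otherwise we take $e=2$, by (G4).

The eigenvalues of $z=(u^N-1)/N$ then also have valuation at least $e$. By the Cayley--Hamilton theorem, $z^i$ is a linear combination of $1,z,\dots,z^{m-1}$ whose coefficients have valuation at least $e\max(0,i-m+1)$. Now
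$$
u=\exp\bigl(N^{-1}\log(1+Nz)\bigr)=\sum_{i\ge0}\frac{z^i}{i!}\prod_{0\le a<i}(1-aN),
$$
and $\ord i!\le i/(\ell-1)$. Hence $\ell^{m-1}u$ is a $\Z_\ell$-linear combination of $1,z,\dots,z^{m-1}$. Since $Nz$ preserves $L$, so does $(\ell N)^{m-1}u$.
\end{proof}

Put $A_\ell=\Gamma_\ell/\Gamma_\ell^+$. The group $\Gamma_\ell^+$ contains the kernel of reduction modulo $\ell$. By Jordan's theorem in the form~\cite[\S5]{Se}, $A_\ell$ has an abelian normal subgroup $A'_\ell$ whose index divides an integer $J$ depending only on $m$. By (G1), the extension $K_\ell/k$ with group $A_\ell$ is unramified at the finite places prime to $\ell$. It is tame above $\ell$. The next lemma is an argument of Serre~\cite{Se}.

\begin{lemma}\label{l.unram}
There is a finite extension $k_1/k$ such that, for all $\ell$, the group $\rho_\ell(G_{k_1})$ lies in the subgroup generated by $\Gamma_\ell^+$ and the inertia groups above $\ell$.
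\end{lemma}

\begin{proof}
This subgroup is normal. It cuts out an extension of $k$ which is unramified at all finite places and abelian over a subextension of degree at most $J$. By Hermite's theorem and the finiteness of narrow class groups, there are only finitely many such extensions. Let $k_1$ be their compositum.
\end{proof}

For $v\mid\ell$, the quotient of $\rho_\ell(I_v)$ by wild inertia is finite and cyclic of order prime to $\ell$. Let $\tau_v\in\rho_\ell(I_v)$ be a lift of a generator, of order prime to $\ell$.

\begin{lemma}\label{l.tame}
Let $\ell$ be large and $1\le N<(\ell-1)/(2c)$. A lattice fixed by $\tau_v^N$ is fixed by $\tau_v$.
\end{lemma}

\begin{proof}
By (G3) and~\cite[Th\'eor\`eme 5.3]{FL}, the characters of $I_v$ on the semisimplification of $\Lambda_0\otimes\bar{\mathbb F}_\ell$ are powers of a fundamental character of some level $b$, with exponents $\sum_{i<b}a_i\ell^i$ where $|a_i|\le c$. The $N$-th power of a ratio of two of them has an exponent of absolute value less than $\ell^b-1$. So it is trivial only if the ratio is trivial.

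The eigenvalues of $\tau_v$ are roots of unity of order prime to $\ell$. Hence distinct eigenvalues have $N$-th powers which are distinct modulo $\ell$. By Lagrange interpolation, $\tau_v\in\bar\Z_\ell[\tau_v^N]$.
\end{proof}

It remains to bound how far $A_\ell$ can move a lattice. We do this by representing its elements by Frobenius elements at small primes, whose eigenvalues cannot all be very close to roots of unity. We use the following form of Linnik's theorem~\cite[Theorem 1.1]{TZ}. Let $E/k$ be Galois and let $A\subset\Gal(E/k)$ be abelian, with fixed field $K$. Let $D_K$ be the absolute discriminant of $K$, and let $\mathcal Q$ be the largest norm of the conductor of a character of $A$. Then every element of $A$ is a Frobenius element at a degree one prime of $k$ which is unramified in $E$ and has norm at most $(2D_K\mathcal Q)^C$. Here $C$ depends only on $[K:\Q]$.

\begin{lemma}\label{l.frob}
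There is a constant $\kappa_1$ with the following property. If $\ell$ is large, $\gamma\in\Gamma_\ell$, and the lattice $L$ is fixed by $\Gamma_\ell^+$, then $\delta(L,\gamma^JL)\le\ell^{\kappa_1}$.
\end{lemma}

\begin{proof}
Implied constants will be independent of $\ell$, $\gamma$ and $L$. Let $a\in A'_\ell$ be the image of $\gamma^J$, and put $b=m!+1$. Let $E$ be the compositum of $K_\ell$ with the layer of degree $\ell^b$ in the cyclotomic $\Z_\ell$-extension of $k$. Then $\Gal(E/k)=A_\ell\times\Z/\ell^b$. Take $A=A'_\ell\times\Z/\ell^b$.

The fixed field $K$ has bounded degree, and over $k$ it is tame and ramified only above $\ell$. The conductors of the characters of $A$ divide $\ell^{b+1}$. So $D_K\mathcal Q\le\ell^{O(1)}$. For each $y\in\Z/\ell^b$ we therefore get a prime of $k$, of prime norm $p\le\ell^{O(1)}$, with Frobenius element $(a,y)$. We have $p\neq\ell$, and $p$ determines $y$. After discarding the places excluded in (G2), we are left with more than $\ell^{m!}$ distinct primes $p$. For each there is a Frobenius element $\phi_p\in\Gamma_\ell$ with image $a$ in $A_\ell$, so that $\phi_pL=\gamma^JL$.

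Let $\omega$ denote the Teichm\"uller character of $\bar\Z_\ell^\times$, and fix a large integer $\kappa_2$. Call $p$ \emph{bad} if some ratio $\beta$ of two eigenvalues of $\phi_p$ satisfies
$$
\omega(\beta)\ne1,\qquad \ord(\beta-\omega(\beta))>\kappa_2 .
$$
Suppose that $p\ne p'$ are bad, with ratios $\beta,\beta'$ such that $\omega(\beta)=\omega(\beta')$. If $\beta=\beta'$, then by (G2) $\beta$ is an algebraic unit whose conjugates all have absolute value $1$. It is then a root of unity other than $1$, which (G2) excludes. So $(pp')^{2c}(\beta-\beta')$ is a nonzero algebraic integer of bounded degree. Its norm is at most $\ell^{O(1)}$ in absolute value and is divisible by $\ell^{\kappa_2}$. This is impossible once $\kappa_2$ is large.

Thus distinct bad primes have distinct values of $\omega(\beta)$. These are $(\ell^{m!}-1)$-th roots of unity, so one of our primes $p$ is not bad.

For this $p$ write $\phi_p=tu=ut$, where $t$ has finite order prime to $\ell$ and $u\in\Gamma_\ell$ is a pro-$\ell$ element. On the generalized $\alpha$-eigenspace of $\phi_p$, the element $t$ is the scalar $\omega(\alpha)$, and $u$ has the eigenvalue $\alpha/\omega(\alpha)$. As $p$ is not bad, eigenvalues of $u$ on different eigenspaces of $t$ differ by an element of valuation at most $\kappa_2$.

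Fix an eigenspace of $t$. The characteristic polynomials of $u$ on this eigenspace and on the sum of the others have a resultant of valuation at most $m^2\kappa_2$. Hence $\ell^{m^2\kappa_2}$ times the projector onto this eigenspace lies in $\bar\Z_\ell[u]$. So $\ell^{m^2\kappa_2}t^{\pm1}\in\bar\Z_\ell[u]$. Since $uL=L$ and $tL=\gamma^JL$, we may take $\kappa_1=m^2\kappa_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.orbits}]
Put $\kappa=\max(2m,2\kappa_1)$. Given $B$, choose $\ell_1>B$ such that, for $\ell\ge\ell_1$, Lemmas~\ref{l.tame} and~\ref{l.frob} apply and
$$
(\ell-1)/(2cJ)\ge\max(B,\sqrt\ell\,).
$$
For each $\ell<\ell_1$ choose a power $N_\ell\ge B$ of $\ell$. Since $\Gamma_\ell$ is an $\ell$-adic Lie group, it has an open subgroup consisting of $N_\ell$-th powers of pro-$\ell$ elements. Choose $k_B\supset k_1$ such that $\rho_\ell(G_{k_B})$ lies in this subgroup for every $\ell<\ell_1$.

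Suppose that $G_{k_B}$ moves $\Lambda$. Then it moves $L=\Lambda_\ell$ for some $\ell$. By (G5), replacing $\Lambda_\ell$ by a $\Gamma_\ell$-translate and keeping the other completions gives a Galois conjugate of $\Lambda$. So it suffices to find the required lattices in $\Gamma_\ell L$.

If $\ell<\ell_1$, or if $\ell\ge\ell_1$ and $\Gamma_\ell^+$ moves $L$, then the orbit of $L$ under some pro-$\ell$ element has length $N\ge\max(B,\ell)$. Lemma~\ref{l.prol} applies to this orbit.

Otherwise $\ell\ge\ell_1$ and $\Gamma_\ell^+$ fixes $L$. By Lemma~\ref{l.unram}, some inertia group above $\ell$ moves $L$, and so its element $\tau_v$ does. By Lemma~\ref{l.tame}, the orbit of $L$ under $\tau_v^J$ has length $N\ge(\ell-1)/(2cJ)$. By Lemma~\ref{l.frob}, its members $L'$ satisfy $\delta(L,L')\le\ell^{\kappa_1}\le N^{2\kappa_1}$.
\end{proof}

\section{Norms on the Griffiths line}\label{s.norms}

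For a filtered vector space or vector bundle $H$, put
$$
\lambda(H)=\bigotimes_i(\det\Gr^i_FH)^{\otimes i}.
$$
Let $T$ be a stable lattice in a de Rham representation $W$ of the Galois group of a finite extension of $\Q_p$, and let $H=D_\dR(W)$. The lattice $T$ defines two norms on $\lambda(H)\otimes\C_p$.

The first is the intrinsic norm of Pila, Shankar and Tsimerman~\cite{PST}. Write $W\otimes\C_p=\bigoplus W_i$, where $W_i=\Gr^i_FH\otimes\C_p(-i)$. The lattice $T\otimes\OO_{\C_p}$ induces a norm on each subquotient $W_{\le i}/W_{<i}$, and hence a norm $\|\cdot\|^\HT_T$ on $\lambda(H)\otimes\C_p$.

For the second, the pair $(T,H\otimes B_\dR^+)$ corresponds to a Breuil--Kisin--Fargues module. Its de Rham specialization is an $\OO_{\C_p}$-lattice $T_\dR\subset H\otimes\C_p$~\cite[8.5]{CK}. The induced lattices in the graded pieces give a norm $\|\cdot\|^\dR_T$. The construction of $T_\dR$ is functorial and commutes with direct sums and Tate twists. Both norms are unchanged by finite extension of the base field.

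Suppose that the base field is unramified and that $W$ is crystalline, with weights in an interval of length at most $p-2$. Then $T_\dR=D\otimes\OO_{\C_p}$, where $D$ is the strongly divisible lattice attached to $T$ by Fontaine and Laffaille. This follows from~\cite[Proposition 4.34]{BMS} and the proof of~\cite[Proposition 4.1.2]{Liu}; see also~\cite[\S2]{Ko}.

Now assume (G1)--(G3), and fix a nonzero vector $\xi$ in the $k$-line $\lambda(M_{0,\dR})$. For a $G_k$-stable lattice $T\subset V_0\otimes\Q_p$ and $*\in\{\HT,\dR\}$, put
\begin{equation}
\mu_p^*(T)=\sum_{v\mid p}n_v\log\|\xi\|^*_{T,v}.
\end{equation}

\begin{lemma}\label{l.smallp}
For each $p$, the function $\mu_p^\HT$ is bounded.
\end{lemma}

\begin{proof}
Let $W$ be a subquotient of the $G_k$-module $V_0\otimes\Q_p$. At $v\mid p$ put $t_v(W)=\sum_i i\dim W_i$, and let $t=\sum_vn_vt_v(W)$. We claim that $t=0$. On an open subgroup of $I_v$, the character $\det W$ equals $\chi^{-t_v(W)}$, where $\chi$ is the cyclotomic character. By (G1), the transfer of $\det W$ to $G_\Q$ is unramified outside $p$. So it is $\chi^{-t}$ times a character of finite order. By (G2), its values at almost all Frobenius elements have absolute value $1$. This proves the claim.

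Fix a composition series of $V_0\otimes\Q_p$, with irreducible quotients $W^a$. Each $W^a$ has finitely many stable lattices up to scaling. So the lattice induced by $T$ on $W^a$ is at bounded distance from $p^{e_a}$ times a fixed lattice, for some integer $e_a$.

Let $v\mid p$. By Sen's theorem~\cite{Sen}, the Hodge--Tate projectors lie in the $\C_p$-algebra generated by $\Gamma_p$. So a fixed power of $p$ times these projectors preserves $T\otimes\OO_{\C_p}$, for every stable $T$. Thus $T\otimes\OO_{\C_p}$ is at bounded distance from the direct sum of its intersections with the Hodge--Tate summands. The projectors respect the composition series. Computing determinants along that series gives
$$
\log\|\xi\|^\HT_{T,v}=\sum_ae_a\,t_v(W^a)\log p+O(1).
$$
Multiply by $n_v$, sum over $v$, and use the claim.
\end{proof}

\begin{lemma}\label{l.largep}
For all large $p$, the function $\mu_p^\dR$ is constant.
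\end{lemma}

\begin{proof}
It suffices to compare stable lattices $T'\subset T$ for which $W=T/T'$ is killed by $p$. Let $D'_v\subset D_v$ be the strongly divisible lattices at $v\mid p$, and put $t_v=\sum_i i\dim\Gr^i_F(D_v/D'_v)$. Morphisms of Fontaine--Laffaille modules are strict, so
$$
\mu^\dR_p(T')-\mu^\dR_p(T)=t\log p,\qquad t=\sum_{v\mid p}n_vt_v .
$$
By~\cite[Th\'eor\`eme 5.3]{FL}, $\det W$ equals $\chi^{-t_v}$ modulo $p$ on $I_v$. By (G1), the transfer of $\det W$ to $G_\Q$ is therefore $\chi^{-t}$ modulo $p$.

Evaluate this identity at the Frobenius element of a fixed prime $q$ which is unramified in $k$ and lies below no place excluded in (G2). We find that $q^{-t}$ is congruent, modulo a prime above $p$, to a product $\alpha$ of Frobenius eigenvalues at places above $q$. Both $t$ and $\alpha$ lie in finite sets independent of $p$, and $|\alpha|=1$. If $t\ne0$ then $q^{-t}\ne\alpha$, and this bounds $p$.
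\end{proof}

\section{Proof of Theorem~\ref{t.height}}\label{s.height}

Let $\HH$ be the summand of $R^n\bar f_*\Omega^\bullet_{\bar X/\bar S}(\log)$ given by $M$, with its Hodge filtration shifted by the Tate twist. By~\cite[\S\S6--7]{IKN}, the logarithmic Hodge cohomology sheaves of $\bar f$ are locally free, the Hodge spectral sequence degenerates, and $\HH$ is Deligne's canonical extension. Put $\lambda=\lambda(\HH)$. This is the Griffiths line bundle, up to torsion. It is big because $r(S)=\dim S$~\cite[\S6]{BBT}.

Normalize $h\ge0$. Bigness gives a dense open set $S_1\subset S$ and a constant $C$ such that
\begin{equation}\label{e.big}
h(s)\le Ch_\lambda(s)+C\qquad(s\in S_1(\Qb)).
\end{equation}
We may enlarge $k'$ and rename it $k$, so that (G1)--(G3) hold and $\bar f$ is defined over $k$.

Choose an integer $N$ such that $\bar f$ spreads out to a projective, log smooth and saturated morphism over $\OO_k[1/N]$, for which the local freeness and degeneration above still hold. We also require the projector to be integral away from $N$, in both de Rham and Betti cohomology, and Lemma~\ref{l.largep} to hold for $p\nmid N$. The model gives norms $\|\cdot\|_v$ on $\lambda$ for $v\nmid N$. Extend it to a model of $(\bar S,\lambda)$ over $\OO_k$, and choose smooth metrics at infinity. These norms compute a Weil height $h_\lambda$. We compare them with the norms of section~\ref{s.norms}.

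\begin{lemma}\label{l.model}
Let $v\mid p$ with $p\nmid N$, and let $s\in S(\bar k_v)$. Then $\|\cdot\|_v=\|\cdot\|_T^\dR$ on $\lambda_s$, where $T$ is the integral $p$-adic realization of $M_s$.
\end{lemma}

\begin{proof}
Let $s$ be defined over a finite extension $K$ of $k_v$, and extend it to an $\OO_K$-point $\bar s$ of the model of $\bar S$. The pullback of $\bar f$ is proper, log smooth and saturated over $\OO_K$ with its standard log structure, and its generic fiber is $X_s$. By base change, its logarithmic de Rham cohomology is free in every degree and is the pullback of that of $\bar f$.

After a finite extension of $K$, a log blow-up of this scheme is semistable~\cite{Sa}. A log blow-up of a log regular scheme does not change logarithmic Hodge or de Rham cohomology~\cite[11.3]{Toric}. For a proper semistable scheme whose logarithmic de Rham cohomology is free in degrees $n$ and $n+1$, \cite[Theorem 8.7]{CK} gives
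$$
H^n(X_{s,\bar K},\Z_p)_\dR=H^n_{\log\dR}\otimes\OO_{\C_p}.
$$
Applying the twist and the projector, we get $T_\dR=\bar s^*\HH\otimes\OO_{\C_p}$. The Hodge filtration of $\bar s^*\HH$ is by direct summands, so the two norms agree.
\end{proof}

At the remaining finite places we use the following result.

\begin{lemma}[{\cite[\S4]{PST}}]\label{l.PST}
Let $v$ be a finite place of $k$. With $T$ as above, the ratio of $\|\cdot\|_v$ and $\|\cdot\|_T^\HT$ on $\lambda_s$ is bounded above and below for $s\in S(\bar k_v)$.
\end{lemma}

We recall the reason. The local monodromy is unipotent, so the logarithmic comparison theorem of~\cite[\S3]{DLLZ} extends the Hodge--Tate filtration to the pro-Kummer \'etale site of $\bar S$. Its graded pieces are the locally free sheaves $\Gr^i_F\HH\otimes\hat\OO(-i)$. Finitely many affinoid perfectoid objects cover $\bar S$, and on each of them the comparison matrices and their inverses are bounded.

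At an archimedean place $v$, let $\|\cdot\|_v^H$ be the Hodge norm on $\lambda$. Let $\psi_v\ge0$ be a Weil function for the divisor $\bar S\setminus S$.

\begin{lemma}\label{l.arch}
Isomorphisms of Hodge structures preserve $\|\cdot\|_v^H$, whether or not they preserve the polarizations. Moreover,
$$
\bigl|\log(\|\cdot\|_v/\|\cdot\|^H_v)\bigr|=O(\log(2+\psi_v)).
$$
\end{lemma}

\begin{proof}
In weight zero, complex conjugation is an isometry from $\det V^{-i,i}$ to $\det V^{i,-i}$. For generators $e_i\in\det V^{i,-i}$, the norm of $\bigotimes e_i^{\otimes i}$ is therefore $\prod_{i>0}|e_i/\bar e_{-i}|^i$. This does not involve the polarization.

By the norm estimates~\cite[Theorem 5.21]{CKS}, the Hodge metric and its inverse are bounded by a power of $2+\psi_v$ in a local frame of $\HH$. The same then holds on each $\Gr_F^i\HH$, which gives the second assertion.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{t.height}]
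Let $g:M_0\to M_s$ be an isomorphism with $\Lambda_g$ fixed by $G_k$. Let $s$ and $g$ be defined over a finite extension $E/k$. Then $g\xi$ is a nonzero $E$-rational vector in $\lambda_s$, and
\begin{equation}\label{e.height}
h_\lambda(s)=-\frac1{[E:\Q]}\sum_wn_w\log\|g\xi\|_w,
\end{equation}
where $w$ runs over the places of $E$. At $w\mid p$, the map $g$ identifies $\Lambda_g\otimes\Z_p$ with the integral realization of $M_s$, compatibly with the de Rham comparison. It therefore preserves both norms of section~\ref{s.norms}.

For $p\nmid N$, Lemma~\ref{l.model} shows that the places above $p$ contribute
$$
-\mu_p^\dR(\Lambda_g\otimes\Z_p)/[k:\Q]
$$
to~\eqref{e.height}. By Lemma~\ref{l.largep}, this is equal to the corresponding contribution to $h_\lambda(s_0)$. For each of the finitely many $p\mid N$, the contribution is bounded independently of $s$ and $g$, by Lemmas~\ref{l.PST} and~\ref{l.smallp}.

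The weighted average of the $\psi_w(s)$ over the archimedean places is $O(1+h(s))$. By Lemma~\ref{l.arch} and the concavity of the logarithm, these places contribute $O(\log(2+h(s)))$. Hence
$$
h_\lambda(s)=O(\log(2+h(s))).
$$
For $s\in S_1$, this and~\eqref{e.big} bound $h(s)$.
\end{proof}

\end{document}
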